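\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sln}{\mathfrak{sl}_N}
\newcommand{\trunk}{\operatorname{trunk}}
\newcommand{\cw}{\operatorname{cw}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\Top}{\operatorname{top}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\KK}{\mathbf{K}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}

\title{HOMFLY homology and the width of concordance classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

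\begin{document}

\begin{abstract}
We prove that the reduced $\sln$ homology of a knot agrees with its HOMFLY homology once $N$ is at least half the trunk of the knot, or at least the carving width of one of its diagrams. The same threshold governs a sequence of concordance homomorphisms $t_N$. We deduce that the cobordism distance from the torus knot $T(p,q)$ to the knots of trunk or treewidth at most $w$ has order exactly $pq/w$, for $w$ up to a fixed multiple of $\min(p,q)$, and we prove the same lower bound for distortion. We also show that torus knots, Lorenz knots and algebraic knots minimize trunk and Gabai width in their concordance classes.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

HOMFLY homology \cite{KhR08b} is the large $N$ limit of the $\sln$ homologies \cite{KhR08a, DGR06, Ras15}. It has found far fewer topological applications than Khovanov homology or knot Floer homology. Ballinger and Conners \cite{BC26} attribute this to the nonlocal nature of its construction, and they have recently extended it to oriented tangles. They observe that, as a result, a knot with a narrow Morse presentation can be handled with Soergel bimodules on few strands \cite[Remark 1.6]{BC26}.

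That observation concerns the cost of a computation. We show that narrowness also leaves a mark on the answer: the width of a knot bounds the value of $N$ at which its $\sln$ homology reaches the HOMFLY limit. Part of this mark survives concordance and changes slowly under cobordism. We obtain four-dimensional lower bounds for trunk, Gabai width, treewidth and distortion, which for the first three are sharp up to at most a constant factor. The proofs use neither gauge theory nor holomorphic curves.

\subsection{Widths of Knots}

Put a knot $K$ in Morse position, and count its intersections with one horizontal plane between each pair of consecutive critical heights. The least possible maximum of these counts is $\trunk(K)$ \cite{Oza10}, and the least possible sum is the \emph{Gabai width}. The trunk is at most twice the bridge number. It can be much smaller, since it stays bounded under iterated connected sum.

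One can also sweep a diagram along a tree. A \emph{carving} of a diagram with at least two crossings is a rooted binary tree whose leaves are the crossings. Each node determines the set $S$ of leaves below it, and the width of the carving is the largest number of edges having exactly one end in such a set $S$. The \emph{carving width} $\cw(K)$ is the least width of a carving of a diagram of $K$. It is comparable to the least treewidth $\tw(K)$ of a diagram, and in particular $\cw(K)\le 4(\tw(K)+1)$ \cite{Bie90}. We set
\[
\omega(K):=\min\big(\tfrac12\trunk(K),\ \cw(K)\big).
\]

Finally, the \emph{distortion} of a closed curve in $\mathbb{R}^3$ is the supremum, over pairs of its points, of arc distance divided by Euclidean distance. We write $\delta(K)$ for the infimum over polygonal representatives of $K$. Appendix \ref{app} shows that $\cw(K)\le 63\,\delta(K)$.

\subsection{Previous Approaches}

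For a torus knot $T(p,q)$ with $p<q$, all of these invariants are known to be large. The trunk is $2p$ \cite{Oza10}. The treewidth is at least $p/3$ \cite{LdM23}, improving on \cite{dMPSS19}. Pardon \cite{Par11} answered a question of Gromov by showing that the distortion is at least $p/160$. These proofs study surfaces in the knot complement, and they say nothing about other knots in the same concordance class.

Concordance bounds are known for two coarser invariants, by way of knot Floer homology. Feller and Krcatovich \cite{FK17} used the invariant $\Upsilon$ of \cite{OSS17} to show that sufficiently twisted quasipositive braids minimize braid index in their concordance classes. Juh\'asz, Miller and Zemke \cite{JMZ20} showed that torus knots minimize bridge number in theirs. A lower bound on braid index or bridge number gives no lower bound on trunk, treewidth or distortion.

On the algebraic side, Rasmussen \cite[Theorems 1 and 2]{Ras15} constructed a spectral sequence from the reduced HOMFLY homology $\overline H(K)$ to the reduced $\sln$ homology $\overline H_N(K)$. He proved that it degenerates for all sufficiently large $N$, depending on $K$. He also constructed a spectral sequence $E(-1)$ with one-dimensional limit. Ballinger \cite{Bal20} extracted a concordance homomorphism $t$ from the version of $E(-1)$ which starts at Khovanov homology, and suggested that much of his construction should extend to $\sln$.

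\subsection{Width and Cobordism}

\subsubsection{Algebra: Stabilization}

We carry out this extension. We write $g_4$ for the smooth slice genus and $-K$ for the concordance inverse of $K$.

\begin{theorem}\label{thm:t}
For each $N\ge2$, the homological degree which survives in the $E(-1)$ spectral sequence on $\overline H_N(K)$ is a concordance homomorphism $t_N(K)\in\Z$, and $|t_N(K)|\le 2g_4(K)$.
\end{theorem}

Up to sign conventions, $t_2$ is Ballinger's invariant. Our main algebraic result says when the dependence on $N$ stops.

\begin{theorem}\label{thm:stab}
Let $N\ge\max(2,\omega(K))$. Then Rasmussen's spectral sequence from $\overline H(K)$ to $\overline H_N(K)$ degenerates, and $t_M(K)=t_N(K)$ for all $M\ge N$.
\end{theorem}

We denote the stable value by $t_\infty(K)$. By the planar separator theorem \cite{LT79}, a knot with $c$ crossings has $\cw(K)=O(\sqrt c)$, so stabilization always occurs by $N=O(\sqrt c)$. The threshold $\frac12\trunk(K)$ cannot be lowered: we will see that $t_{n-1}\ne t_\infty$ on $T(n,n+1)$.

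\subsubsection{Topology: Distance to Narrow Knots}

Let $\Delta^2$ be the full twist on $n$ strands. For an $n$-strand braid $\beta$ with exponent sum $e(\beta)$ whose closure $\hat\beta$ is a knot, put
\[
\operatorname{def}(\beta):=2g_4(\hat\beta)-e(\beta)+n-1 .
\]
This is the defect in the slice--Bennequin inequality, and it vanishes if $\beta$ is quasipositive. Let $m(n,N)$ be the minimum of $\sum_i\binom{\lambda_i}{2}$ over the partitions $\lambda$ of $n$ with at most $N$ parts. Then
\begin{equation}\label{eq:m}
m(n,n-1)=1,\qquad m(n,N)\ge\frac{n(n-N)}{2N}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $2\le N<n$ and $k\ge 0$, and let $K$ be the closure of $\Delta^{2k}\beta$, with $\beta$ as above. Every knot $J$ with $\omega(J)\le N$ satisfies
\[
g_4(K\#-J)\ \ge\ \tfrac14\big(2k\,m(n,N)-\operatorname{def}(\beta)\big).
\]
\end{theorem}

\begin{cor}\label{cor:conc}
Let $K$ be the closure of $\Delta^{2k}\beta$, where $n\ge3$ and $2k>\operatorname{def}(\beta)$. Every knot $J$ concordant to $K$ has Gabai width at least $2n^2$ and satisfies
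\[
\trunk(J)\ge2n,\qquad \tw(J)\ge \frac n4-1,\qquad \delta(J)\ge\frac n{63}.
\]
The bounds on trunk and Gabai width are attained by $K$.
\end{cor}

The hypothesis holds for any braid after adding enough full twists. It holds for a quasipositive braid after adding one. Torus knots, Lorenz knots \cite{BW83} and algebraic knots are closures of positive braids containing a full twist, so all of them are covered. For $n=2$ the statements about trunk and Gabai width only say that $K$ is not slice.

For torus knots we determine the order of magnitude of the distance.

\begin{theorem}\label{thm:torus}
Let $p<q$ be coprime, and let $2\le N\le p/2$.
\begin{enumerate}
\item Every knot $J$ with $\omega(J)\le N$ satisfies $g_4(T(p,q)\#-J)\ge pq/(16N)$.
\item Some knot $J$ with $\trunk(J)\le2N$ and $\cw(J)\le 2N$ satisfies $g_4(T(p,q)\#-J)\le pq/N$.
\end{enumerate}
\end{theorem}

Taking $N=\lfloor 63\delta\rfloor$ gives a robust form of Pardon's theorem. If $1\le\delta\le p/126$, then at least $pq/(1008\,\delta)$ crossing changes are needed to turn $T(p,q)$ into a knot of distortion at most $\delta$, even if arbitrary concordances are allowed along the way.

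\begin{remark}
We prove no upper bound matching the last statement, and we have not optimized the constants. We also do not construct cobordism maps on HOMFLY homology. All of our maps are built at finite $N$, and Theorem \ref{thm:stab} transfers their consequences to the limit. For the same reason, our proofs are logically independent of \cite{BC26}.
\end{remark}

\subsection{Structure}

Section \ref{sec:back} recalls the Khovanov--Rozansky complex and records three operators on a crossing. Section \ref{sec:t} proves Theorem \ref{thm:t}. Section \ref{sec:stab}, which contains the main new idea, proves Theorem \ref{thm:stab}. Section \ref{sec:twist} studies full twists and deduces the topological results. Appendix \ref{app} compares distortion with carving width.

\section{Background}\label{sec:back}

\subsection{Koszul Factorizations}

We work over $\C$. All commutators and tensor products follow the Koszul sign rule. We write $(a\,|\,b)$ for the matrix factorization with even generator $1$, odd generator $\theta$, and differential $d\theta=a$, $d1=b\theta$. There are standard isomorphisms
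\begin{equation}\label{eq:row}
(a_1|b_1)\otimes(a_2|b_2)\ \cong\ (a_1|b_1+ra_2)\otimes(a_2|b_2-ra_1)\ \cong\ (a_1+ra_2|b_1)\otimes(a_2|b_2-rb_1)
\end{equation}
for any ring element $r$.

\begin{lemma}\label{lem:excl}
Let $a_1,\dots,a_r$ be a regular sequence of homogeneous polynomials, and let $Y$ be a factorization with potential $-\sum a_ib_i$. Then the projection $\bigotimes_i(a_i|b_i)\otimes Y\to Y/(a_1,\dots,a_r)Y$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Grade the kernel by the number of $\theta$'s from the rows $(a_i|b_i)$. The part of $d$ which lowers this grading is exact, so it has a $\C$-linear contraction $s$ of degree $1$. Then $ds+sd$ is the identity plus a nilpotent operator.
\end{proof}

\subsection{The Khovanov--Rozansky Complex}

Fix a potential $P\in x^2\C[x]$. Let $D$ be an oriented tangle diagram, possibly with bivalent marks, and give each edge $e$ a variable $x_e$. A mark with incoming variable $x$ and outgoing variable $x'$ is assigned the \emph{arc} $\big(x-x'\,\big|\,\frac{P(x)-P(x')}{x-x'}\big)$.

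At a crossing, call the incoming variables $x_1,x_2$ and the outgoing variables $x_3,x_4$, so that the oriented resolution joins $x_1$ to $x_3$. Put
\[
\ell=x_1+x_2-x_3-x_4,\qquad \mu=x_3-x_1,\qquad \nu=x_3-x_2 .
\]
There are unique $u\in\C[x_1,\dots,x_4]$ and $Q\in\C[x_1,x_2,x_3]$, both linear in $P$, with
\[
P(x_1)+P(x_2)-P(x_3)-P(x_4)=\ell u+\mu\nu Q .
\]
Define
\[
O=(\mu\,|\,\nu Q),\qquad B=(\mu\nu\,|\,Q),\qquad V=(\nu\,|\,\mu Q).
\]
After tensoring with $(\ell|u)$, these are respectively the oriented resolution, the wide edge, and the pair of arcs joining $x_1$ to $x_4$ and $x_2$ to $x_3$. There are morphisms
\[
\chi_0\colon O\to B,\quad 1\mapsto\nu,\ \theta\mapsto\theta;\qquad\qquad \chi_1\colon B\to O,\quad 1\mapsto1,\ \theta\mapsto\nu\theta,
\]
and both composites are multiplication by $\nu$. For a positive crossing $c$, let $X_c$ be the cone of $\chi_0$, placed in \emph{cube degrees} $0$ and $1$. For a negative crossing, let $X_c$ be the cone of $\chi_1$, placed in cube degrees $-1$ and $0$. The crossing is assigned $(\ell|u)\otimes X_c$.

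Let $C(D)$ be the tensor product over all marks and crossings. Up to a mirror convention, this is the complex of \cite{KhR08a}, in the form used in \cite{Ras15}. We give it the \emph{total} differential $d=d_0+d_1$, where $d_0$ is the differential of the factorizations and $d_1$ is the cube differential. The \emph{total parity} is the parity within the factorizations plus the cube degree.

Let $F^kC(D)$ be the part of cube degree at least $k$. A map has \emph{filtration $\ge j$} if it takes each $F^k$ into $F^{k+j}$, and it is \emph{filtered} if this holds with $j=0$. Adding or removing a mark changes $C(D)$ by a filtered homotopy equivalence over the remaining variables. Cancelling the matrix entry $1$ in $\chi_0$ or $\chi_1$ gives a homotopy equivalence
\begin{equation}\label{eq:virtual}
X_c\simeq V
\end{equation}
up to a parity shift. This equivalence is not filtered.

For $P=x^{N+1}$ we use the $q$-grading with $\deg x_e=2$ and $\deg d_0=N+1$. The generator $1$ has degree $-1$ in $B$ and degree $0$ in all other rows. We need the following results.

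\begin{theorem}[\cite{KhR08a}]\label{thm:KR}
Let $P=x^{N+1}$.
\begin{enumerate}
\item The two sides of an oriented Reidemeister move give homotopy equivalent complexes over the homotopy category of factorizations, up to shifts of $q$-degree and parity.
\item For a resolution $\Gamma$ of a closed diagram, $H(C(\Gamma),d_0)$ is finite-dimensional. It is concentrated in one parity, that of the number of Seifert circles, and its graded dimension is the evaluation of $\Gamma$ from \cite{MOY98}.
\end{enumerate}
\end{theorem}

If $\Gamma$ is a resolution of a closed $n$-strand braid, this evaluation is a quantum trace on $(\C^N)^{\otimes n}$. Each wide edge acts by $q+q^{-1}$ times the projection onto $\Lambda^2\C^N$.

\subsection{The Reduced Complex}

Let $D$ be a knot diagram with a base mark, and let $x_0$ be one of the two variables at that mark. Let $R'$ be the quotient of $\C[x_e]$ by the linear forms $\ell$ and $x-x'$ of all crossings and marks. Put $R=R'/(x_0)$. This is a polynomial ring with as many variables as $D$ has crossings, and we let $\fm$ be the ideal generated by the $x_e$. Define
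\[
X(D)=\bigotimes_cX_c\quad\text{over }R,
\]
and let $X'(D)$ be the same product over $R'$. We write $X_P(D)$ to record the potential, and $X_N(D)$ when $P=x^{N+1}$.

The only relation among the linear forms is that they sum to zero. By \eqref{eq:row} we may therefore replace the first entry of the row at the base mark by $0$, and then apply Lemma \ref{lem:excl} to the other linear rows. This gives filtered maps
\begin{equation}\label{eq:red}
C(D)\longrightarrow X'(D)\otimes(0\,|\,P'(x_0)),\qquad C(D)/x_0\longrightarrow X(D)\otimes(0\,|\,0),
\end{equation}
which are isomorphisms on $d_0$-homology.

\begin{lemma}\label{lem:parity}
The homology $H(X_N(D),d_0)$ is finite-dimensional, and it lies in a single parity of the factorizations, the same for all resolutions $\Gamma$. The graded dimension of its summand at $\Gamma$ is the evaluation of $\Gamma$ divided by the quantum integer $[N]$.
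\end{lemma}

\begin{proof}
By \eqref{eq:red}, $H(C(\Gamma))$ is built from the kernel and cokernel of $x_0^N$ on $H(X'(\Gamma))$, and it vanishes in one parity. By the graded Nakayama lemma, $H(X'(\Gamma))$ then lies in one parity, and $x_0$ acts injectively on it. So it is free over $\C[x_0]$, and $H(X(\Gamma))=H(X'(\Gamma))/x_0$. The claims now follow from Theorem \ref{thm:KR}(2).
\end{proof}

The cube filtration on $X_N(D)$ gives a spectral sequence whose $E_2$ page is, by definition, $\overline H_N(K)$ \cite{Ras15}. This is the $E(-1)$ spectral sequence of Theorem \ref{thm:t}. To find its limit, note that the forms $\pm\nu_c$ are the differences of consecutive variables along the knot. They therefore form a basis of the linear forms in $R$. By \eqref{eq:virtual} and Lemma \ref{lem:excl},
\begin{equation}\label{eq:total}
H(X(D),d)\cong H\Big(\bigotimes_c(\nu_c\,|\,\mu_cQ_c)\Big)\cong\C .
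\end{equation}

\subsection{Three Operators}

Write a crossing as the cone of $\chi\colon Y\to Z$, where $\{Y,Z\}=\{O,B\}$, and let $\chi'\colon Z\to Y$ be the other map. Define $\psi_O(1)=\nu\theta$ and $\psi_B(1)=\theta$. Define $k\colon Z\to Y$ by $k(1)=\theta$. All three maps kill $\theta$. On $X_c=Y\oplus Z$ put
\[
d=\begin{pmatrix}-d_Y&0\\ \chi&d_Z\end{pmatrix},\qquad
\psi=\begin{pmatrix}-\psi_Y&0\\0&\psi_Z\end{pmatrix},\qquad
\xi=\begin{pmatrix}0&\chi'\\0&0\end{pmatrix},\qquad
\kappa=\begin{pmatrix}0&k\\0&0\end{pmatrix}.
\]
The operators $\psi,\xi,\kappa$ do not depend on $P$. The first two are odd and the third is even. The operator $\psi$ preserves cube degree, while $\xi$ and $\kappa$ lower it by one.

\begin{lemma}\label{lem:ops}
We have $\psi^2=0$, $d=d|_{P=0}+Q\psi$ and $[d_0,\xi]=0$. Moreover
\[
[d,\psi]=\mu\nu,\qquad [d,\xi]=\nu,\qquad [d,\kappa]=\psi-\mu\xi .
\]
\end{lemma}

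\begin{proof}
Evaluating on $1$ and $\theta$ gives $\chi\psi_Y=\psi_Z\chi$, $k\chi=\psi_Y$, $\chi k=\psi_Z$ and $d_Yk+kd_Z=\mu\chi'$, for both signs of the crossing. The rest is matrix multiplication.
\end{proof}

Adding these homotopies along a strand gives the following familiar fact.

\begin{cor}\label{cor:slide}
If the edges $e,e'$ lie on the same component of a closed diagram, then $x_e-x_{e'}=[d,\Xi]$ on $C(D)$ for an odd operator $\Xi$ of filtration $\ge-1$. On $X(D)$ we have $x_e=[d,\Xi_e]$, where $\Xi_e$ is a signed sum of operators $\xi_c$. In particular, $\fm$ annihilates the $E_2$ page of $X_P(D)$ for every $P$.
\end{cor}

\section{Concordance Homomorphisms}\label{sec:t}

Throughout this section $P=x^{N+1}$ and $A=\C[x]/(x^N)$.

\subsection{Invariance}

For a filtered complex $Y$, let $\Top(Y)$ be the largest $k$ such that $F^kY$ contains a cycle which is nonzero in $H(Y)$.

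\begin{definition}
We set $t_N(K):=\Top(X_N(D))$ for a based diagram $D$ of $K$. By \eqref{eq:red}, this equals $\Top(C(D)/x_0)$.
\end{definition}

Let $\tau,\tau'$ be tangle diagrams with the same boundary. The complex $\Hom(C(\tau),C(\tau'))$ of maps linear over the boundary variables has a finite filtration by cube degree. The $E_2$ page of its spectral sequence in degree $k$, which we call $E^k(\tau,\tau')$, is the space of morphisms of cube degree $k$ in the category of Theorem \ref{thm:KR}(1). Here we allow all $q$-degrees and both parities. Convergence of the spectral sequence gives the next lemma.

\begin{lemma}\label{lem:lift}
If $E^k(\tau,\tau')=0$ for all $k\neq0$, then every element of $E^0(\tau,\tau')$ is induced by a filtered morphism commuting with $d$. If $E^k(\tau,\tau')=0$ for all $k<-a$, then every morphism commuting with $d$ is homotopic to one of filtration $\ge-a$.
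\end{lemma}

\begin{prop}\label{prop:reid}
A Reidemeister move induces a filtered map $C(D)\to C(D')$ which is linear over the variables outside the move and is an isomorphism on $E_2$. The same holds modulo $x_0$ if the move avoids the base mark. Hence $t_N$ is a knot invariant.
\end{prop}

\begin{proof}
It suffices to treat the moves I and II and the braidlike move III. So we may assume that the move replaces $\tau$ by a tangle $\tau'$ which is crossingless or a braid. Theorem \ref{thm:KR}(1) gives $E^k(\tau,\tau')\cong E^k(\tau',\tau')$. If $\tau'$ is crossingless, this vanishes for $k\ne0$. If $\tau'$ is a braid, its complex is invertible by move II, so $E^k(\tau',\tau')$ is the corresponding group for the identity braid and again vanishes for $k\neq 0$.

By Lemma \ref{lem:lift}, the equivalence of Theorem \ref{thm:KR}(1) lifts to a filtered morphism. Tensoring with the rest of the diagram gives a filtered map which is a homotopy equivalence on $E_1$. Finally, a based diagram on $S^2$ is a diagram of a long knot. Any two such diagrams of $K$ are related by moves away from the base mark.
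\end{proof}

\subsection{Bands}

Let $D$ be a diagram of a link with $r$ components. By \eqref{eq:virtual}, $C(D)$ is homotopy equivalent to a product of arcs, so
\begin{equation}\label{eq:unlink}
H(C(D),d)\cong A^{\otimes r}.
\end{equation}
Each edge variable acts as the variable of its component. This homology lies in a single total parity, equal to $r$ plus a constant which depends only on the signs of the crossings.

Suppose $L$ and $L'$ differ by an oriented band. Choose diagrams which agree outside a crossingless disk. In the disk, $L$ contributes $(\ell|u)\otimes O$ and $L'$ contributes $(\ell|u)\otimes V$. By \eqref{eq:row} we have $(\mu|\nu Q)\otimes(\nu|0)\cong(\mu|0)\otimes(\nu|\mu Q)$. This gives an isomorphism of filtered complexes
\begin{equation}\label{eq:band}
C(L)\otimes(\nu\,|\,0)\ \cong\ C(L')\otimes(\mu\,|\,0).
\end{equation}
The two sides are the cones of $\nu$ and $\mu$. The form $\nu$ is the difference of variables on the two arcs of $L$ in the disk, and $\mu$ is the same for $L'$.

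\begin{lemma}\label{lem:saddle}
Suppose the band fuses two components of $L$. Then there are filtered maps $C(L)\to C(L')$ and $C(L')\to C(L)$, linear over the edge variables, which induce respectively a surjection and an injection on total homology.
\end{lemma}

\begin{proof}
Each map is the inclusion into one side of \eqref{eq:band} followed by the projection from the other. The homology of the left side is $\operatorname{coker}\nu$ in the parity of $H(C(L))$ and $\ker\nu$ in the other parity. On the right side $\mu$ acts as zero on homology, so we get two copies of $H(C(L'))$. Since $H(C(L))$ and $H(C(L'))$ have opposite parities, $\operatorname{coker}\nu$ is the quotient copy and $\ker\nu$ is the copy coming from the subcomplex.
\end{proof}

\begin{lemma}\label{lem:ribbon}
If the knot $K'$ is obtained by $r$ fusion bands from the split union of $K$ with an $r$-component unlink, then $t_N(K')=t_N(K)$.
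\end{lemma}

\begin{proof}
Keep the base mark on $K$ away from all moves. Proposition \ref{prop:reid} and Lemma \ref{lem:saddle} give filtered $\C[x_0]$-linear maps in both directions between $C(K)\otimes A^{\otimes r}$ and $C(K')$. On total homology they are a surjection $A^{\otimes(r+1)}\to A$ and an injection $A\to A^{\otimes(r+1)}$. Both are module maps, where all the variables $x_0,\dots,x_r$ act on $A$ as $x_0$.

The surjection takes $1$ to a unit, so it is an isomorphism on $A\otimes1^{\otimes r}$. The injection lands in the common kernel of the forms $x_i-x_0$. This kernel has dimension $N$, and it is generated over $\C[x_0]$ by $\prod_{i=1}^r\sum_{j}x_0^jx_i^{N-1-j}$. Taking the coefficient of $(x_1\cdots x_r)^{N-1}$ maps it isomorphically onto $A$.

We thus have filtered $\C[x_0]$-linear quasi-isomorphisms in both directions between $C(K)$ and $C(K')$. These complexes are free over $\C[x_0]$, so the maps remain quasi-isomorphisms modulo $x_0$.
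\end{proof}

The maps of Lemma \ref{lem:saddle} compose to zero around a handle in the reduced theory, so the genus bound needs a different argument.

\begin{lemma}\label{lem:genus}
If the knots $K$ and $K'$ are each obtained by one oriented band from the same two-component link $L$, then $|t_N(K)-t_N(K')|\le2$.
\end{lemma}

\begin{proof}
We work modulo $x_0$, with a diagram of $L$ in which both bands are short. Suppose $y-y'=[d,\Xi]$ on a filtered complex $Y$, with $\Xi$ of filtration $\ge-1$. Then the triangular matrix with entry $\pm\Xi$ is an isomorphism from $Y\otimes(y|0)$ to $Y\otimes(y'|0)$. Both it and its inverse have filtration $\ge-1$, so the values of $\Top$ on these two cones differ by at most $1$.

Let $T$ be the value of $\Top$ on the complex \eqref{eq:band} for $L$ and $K$. By Corollary \ref{cor:slide}, we may apply the previous paragraph to $\mu$ and $0$ on $C(K)$, which gives $T\le t_N(K)+1$. The inclusion of $C(K)$ in the cone of $\mu$ is filtered and injective on homology, so $T\ge t_N(K)$. In the same way $t_N(K')\le T'\le t_N(K')+1$.

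The two forms $\nu,\nu'$ on $L$ are each a difference of variables on the two components. By Corollary \ref{cor:slide} they agree up to sign and a homotopy of filtration $\ge-1$. Hence $|T-T'|\le1$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:t}]
Suppose $K$ and $J$ cobound a surface of genus $g$. By the normal form for cobordisms \cite[Proposition 2.6.11]{OSS15}, there are knots $K'$ and $J'$, obtained from $K$ and $J$ as in Lemma \ref{lem:ribbon}, which differ by $2g$ oriented bands. We may take the bands to be disjoint.

Any one band splits $K'$ into two components. Since $J'$ is connected, some other band joins these components again. Continuing in this way, we pass from $K'$ to $J'$ in $g$ steps of the kind treated in Lemma \ref{lem:genus}. Hence $|t_N(K)-t_N(J)|\le2g$.

A connected sum formed at the base marks has $X(D\#D')=X(D)\otimes_\C X(D')$. So $t_N$ is additive by \eqref{eq:total} and the K\"unneth formula, and it vanishes on the unknot.
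\end{proof}

\section{Stabilization}\label{sec:stab}

\subsection{General Framework}

Fix a based knot diagram $D$. Let $\KK=R\otimes\Lambda(\psi_c)$ be the Koszul complex with one generator for each crossing and with $\partial\psi_c=\mu_c\nu_c$. By Lemma \ref{lem:ops}, $\KK$ acts on $X(D)$, and $[d,y]=\partial y$ for $y\in\KK$. Write $Z$ for the module of cycles in $\KK_1$.

The potential enters $X(D)$ only through $Z$. Let $Q_c^{(k)}$ be the polynomial $Q$ at the crossing $c$ for the potential $x^k$. For $P=\sum_kp_kx^k$ we have
\[
d_P=d_{P=0}+\sum_kp_kh_k,\qquad h_k:=\sum_cQ_c^{(k)}\psi_c\in Z .
\]
A related algebra of homotopies for symmetric functions is used for braids by Gorsky, Hogancamp and Mellit \cite{GHM24}.

\begin{definition}
A cycle $y\in Z$ is \emph{negligible} if there is an even $R$-linear operator $\Theta$ on $X(D)$, of filtration $\ge-1$, such that $y=[d_P,\Theta]$ for every $P$.
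\end{definition}

The negligible cycles form an $R$-submodule of $Z$. We will show that $h_k$ is negligible when $k$ exceeds the width of $D$, and then that negligible terms can be removed from the differential.

\begin{lemma}\label{lem:negl}
The following cycles are negligible:
\begin{enumerate}
\item the elements of $\partial\KK_2$;
\item the elements of $\fm Z$;
\item the elements $\nu_c\pi-r\psi_c$, where $\pi\in\KK_1$ and $r\in R$ satisfy $\partial\pi=r\mu_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use $\partial y=[d,y]$. For (2), Corollary \ref{cor:slide} gives $x_ey=[d,\Xi_ey]$ for $y\in Z$. For (3), Lemma \ref{lem:ops} gives
\[
[d,\ \xi_c\pi-r\kappa_c]=\nu_c\pi-r\mu_c\xi_c-r(\psi_c-\mu_c\xi_c)=\nu_c\pi-r\psi_c. \qedhere
\]
\end{proof}

\subsection{Cut Data}

We collect the cycles $h_k$ into a series in a formal variable $z$. For monic polynomials $f,g\in R[z]$ of the same degree $n$, put
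\[
\lambda(f,g)=\frac{\log(f/g)}{f-g}:=\sum_{j\ge0}\frac{(-1)^j(f-g)^j}{(j+1)\,g^{j+1}}\ \in\ z^{-n}R[[z^{-1}]].
\]
At a crossing $c$, put $f_c=(z-x_1)(z-x_2)$ and $g_c=(z-x_3)(z-x_4)$. Then $f_c-g_c=\mu_c\nu_c$. Expanding $\log(f_c/g_c)$ in power sums, and dividing by $\mu\nu$ in $\C[x_1,x_2,x_3]$, gives
\begin{equation}\label{eq:gen}
\sum_c\lambda(f_c,g_c)\psi_c=-\sum_{k\ge2}\frac{h_k}{k}\,z^{-k}.
\end{equation}

\begin{definition}
A \emph{cut datum} of degree $n$ for a set $S$ of crossings is a triple $(f,g,\pi)$ as follows. The polynomials $f$ and $g$ are products of $n$ factors of the form $z-x_e$, with $f/g=\prod_{c\in S}f_c/g_c$. The element $\pi\in\KK_1[z]$ has degree less than $n$, and $\partial\pi=f-g$. The \emph{error} of the datum is
\[
\err(f,g,\pi)=\sum_{c\in S}\lambda(f_c,g_c)\psi_c-\lambda(f,g)\pi .
\]
\end{definition}

Applying $\partial$ to either term of the error gives $\log(f/g)$, so its coefficients lie in $Z$. Call a datum \emph{$w$-good} if the coefficient of $z^{-k}$ in its error is negligible for all $k>w$. A single crossing has the datum $(f_c,g_c,\psi_c)$, with error zero. At the other extreme, if the datum $(1,1,0)$ for the set of all crossings is $w$-good, then \eqref{eq:gen} shows that $h_k$ is negligible for all $k>w$. We pass from one extreme to the other by two operations.

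\begin{lemma}[Gluing]\label{lem:glue}
If $(f_1,g_1,\pi_1)$ and $(f_2,g_2,\pi_2)$ are $w$-good data for disjoint sets, then
\[
(f,g,\pi)=(f_1f_2,\ g_1g_2,\ f_2\pi_1+g_1\pi_2)
\]
is a $w$-good datum for their union.
\end{lemma}

\begin{proof}
Clearly $\partial\pi=f-g$. Put $a_i=\pi_i/g_i$ and $v_i=\partial a_i=f_i/g_i-1$. Then $\pi/g=(1+v_2)a_1+a_2$. It follows that
\[
\lambda(f,g)\pi-\lambda(f_1,g_1)\pi_1-\lambda(f_2,g_2)\pi_2=G_1(v_1,v_2)\,a_1+G_2(v_1,v_2)\,a_2
\]
for universal power series $G_1,G_2$ in two variables. Additivity of the logarithm says that $v_1G_1+v_2G_2=0$ as a formal identity. So $G_1=-v_2G$ and $G_2=v_1G$ for some power series $G$, and the displayed expression equals $\partial(G\,a_1a_2)$. Its coefficients are negligible by Lemma \ref{lem:negl}(1).
\end{proof}

\begin{lemma}[Cancellation]\label{lem:cancel}
Let $(f,g,\pi)$ be a $w$-good datum of degree $n$. Suppose $f=(z-x)f'$ and $g=(z-x)g'$ for an edge variable $x$, and write $\pi=(z-x)\pi'+\pi(x)$. Then $\pi(x)\in Z$, and $(f',g',\pi')$ is a datum for the same set. It is $w$-good if $n\le w$, or if $\pi(x)$ is negligible.
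\end{lemma}

\begin{proof}
We have $\partial\pi(x)=f(x)-g(x)=0$, and hence $\partial\pi'=f'-g'$. Since $\lambda(f',g')=(z-x)\lambda(f,g)$,
\[
\err(f',g',\pi')=\err(f,g,\pi)+\lambda(f,g)\,\pi(x).
\]
This settles the case where $\pi(x)$ is negligible. In general $\lambda(f,g)\equiv z^{-n}$ modulo $\fm$. By Lemma \ref{lem:negl}(2), every coefficient of $\lambda(f,g)\pi(x)$ other than that of $z^{-n}$ is then negligible.
\end{proof}

Each cancellation can spoil only one coefficient, and its position is the current degree. This is why the errors do not accumulate over a long computation.

\begin{prop}\label{prop:width}
Let $w\ge2$. Suppose that $D$ has a carving of width at most $w$, or that $D$ is in Morse position and meets each horizontal line in at most $2w$ points. Then $h_k$ is negligible for all $k>w$.
\end{prop}

\begin{proof}
Suppose first that we have a carving. For the set $S$ at each node, we construct a $w$-good datum in which $f$ is the product of $z-x_e$ over the edges entering $S$, and $g$ is the product over the edges leaving $S$. This datum has degree at most $w/2$.

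At a leaf, start from $(f_c,g_c,\psi_c)$ and cancel any loops. At any other node, glue the data of the two children. The result has degree at most $w$, so we may cancel the edges running between the two children. At the root we obtain $(1,1,0)$.

Now suppose $D$ is in Morse position, with crossings and extrema at distinct heights. We scan upwards. At each generic level we construct a $w$-good datum for the crossings below that level. Here $f$ is the product over the downward strands at the level and $g$ is the product over the upward strands, so the degree is at most $w$.

At a minimum, multiply $f,g,\pi$ by the new factor $z-x$, which does not change the error. At a maximum, cancel a factor; this happens in degree at most $w$. At a crossing there are three cases.

\emph{Both strands point up.} Then $f_c$ divides $g$. Gluing gives $(ff_c,\ gg_c,\ f_c\pi+g\psi_c)$. All three entries are divisible by $f_c$, so we cancel it with zero remainder.

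\emph{Both strands point down.} Then $g_c$ divides $f$. Gluing in the other order gives $(f_cf,\ g_cg,\ f\psi_c+g_c\pi)$, and we cancel $g_c$ with zero remainder.

\emph{The strands point in opposite directions.} The two lower edges are joined in the oriented resolution, so their variables are $x_1,x_3$ or $x_2,x_4$. In the first case $g=(z-x_1)\tilde g$, and $z-x_3$ divides $f$. Glue to obtain $(ff_c,\ gg_c,\ f_c\pi+g\psi_c)$, and cancel $z-x_1$ with zero remainder. The third entry becomes $(z-x_2)\pi+\tilde g\psi_c$. Now cancel $z-x_3$. The remainder is
\[
\nu_c\,\pi(x_3)+\tilde g(x_3)\psi_c,\qquad\text{where}\quad\partial\pi(x_3)=-g(x_3)=-\tilde g(x_3)\mu_c ,
\]
and this is negligible by Lemma \ref{lem:negl}(3). The second case is the same with $(x_1,x_3)$ and $(x_2,x_4)$ interchanged. This interchange negates both $\mu_c$ and $\nu_c$, so Lemma \ref{lem:negl}(3) applies again.

Above the diagram we reach $(1,1,0)$.
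\end{proof}

\subsection{Changing the Potential}

A homotopy of filtration $\ge-1$ would not in general preserve a filtration. Here it does, after passing to $E_1$, because of Lemma \ref{lem:parity}.

\begin{prop}\label{prop:deform}
Let $2\le N<M$, and suppose $h_{N+1}$ and $h_{M+1}$ are negligible. Then the spectral sequences of $X_N(D)$ and $X_M(D)$ are isomorphic from $E_2$ onwards, preserving cube degree.
\end{prop}

\begin{proof}
Let $P=x^{N+1}+x^{M+1}$. Let $\hat R$ be the completion of $R$ at $\fm$, and put $\hat X=X\otimes_R\hat R$. We claim that there are filtered homotopy equivalences over $\C$
\begin{equation}\label{eq:two}
X_M(D)\simeq X_P(D),\qquad X_N(D)\simeq\hat X_P(D).
\end{equation}
This suffices. Indeed, $\hat R$ is flat over $R$, and $\fm$ annihilates the $E_2$ page of $X_P(D)$ by Corollary \ref{cor:slide}. So the map $X_P(D)\to\hat X_P(D)$ is an isomorphism on $E_2$.

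We prove both claims at once. Let $\{a,b\}=\{M,N\}$. Give $X=X_a(D)$ its $q$-grading, write $d=d_0+d_1$ for its differential, and put $h=h_{b+1}$. We consider the family $d_\eta=d+\eta h$ for $\eta\in\C$.

Choose a homogeneous deformation retraction $(i,p,s)$ of $(X,d_0)$ onto its finite-dimensional homology $E$. We require it to preserve cube degree and to satisfy $s^2=0$, $si=0$ and $ps=0$. Apply the perturbation lemma \cite{Cra04} to $d_1+\eta h$. The operator $sd_1$ raises the cube degree, which is bounded, and the operator $sh$ has $q$-degree $2(b-a)$. If $b<a$, the perturbation series are therefore locally finite on $X$. If $b>a$, they converge on $\hat X$.

We obtain a filtered deformation retraction $(i_\eta,p_\eta,s_\eta)$ of $(X,d_\eta)$, or of $(\hat X,d_\eta)$, onto a filtered complex $(E,D_\eta)$. Since $E$ is finite-dimensional, $D_\eta$ and the operator $\Theta_\eta$ below are polynomial in $\eta$ for degree reasons. It remains to show that $(E,D_0)\cong(E,D_1)$ as filtered complexes.

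Write $h=[d_\eta,\Theta]$ with $\Theta$ even and of filtration $\ge-1$. Differentiate $D_\eta=p_\eta d_\eta i_\eta$ and $p_\eta i_\eta=1$ with respect to $\eta$. This gives
\[
\dot D_\eta=p_\eta hi_\eta+[D_\eta,\,p_\eta\dot{i}_\eta]=[D_\eta,\Theta_\eta],\qquad \Theta_\eta:=p_\eta\Theta i_\eta+p_\eta\dot{i}_\eta .
\]
The operator $\Theta_\eta$ is even and has filtration $\ge-1$. By Lemma \ref{lem:parity}, total parity on $E$ is cube degree plus a constant. An even operator on $E$ therefore has no component of cube degree $-1$, so $\Theta_\eta$ is filtered.

Solve the linear equation $\dot G_\eta=-\Theta_\eta G_\eta$ with $G_0=1$. Each $G_\eta$ is a filtered automorphism of $E$, and $G_\eta^{-1}D_\eta G_\eta$ is constant. This proves \eqref{eq:two}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Since $N\ge\omega(K)$, some diagram of $K$ satisfies the hypothesis of Proposition \ref{prop:width} with $w=N$. In the Morse case, this diagram is a generic projection to a vertical plane. So Proposition \ref{prop:deform} applies for every $M>N$. It gives $t_M(K)=t_N(K)$ and $\dim\overline H_M(K)=\dim\overline H_N(K)$.

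For large $M$ we have $\dim\overline H_M(K)=\dim\overline H(K)$ by \cite[Theorem 1]{Ras15}. The spectral sequence from $\overline H(K)$ to $\overline H_N(K)$ thus begins and ends with spaces of the same finite dimension, so it degenerates.
\end{proof}

\begin{warning}
We have only compared nonzero potentials. The argument does not identify the $E_2$ page of $X_{P=0}(D)$ with HOMFLY homology, and for diagrams which are not braid closures these can differ; see the discussion of Reidemeister IIb in \cite{BC26}. Lemma \ref{lem:parity} is the step which fails at $P=0$.
\end{warning}

\section{Full Twists}\label{sec:twist}

We now show that a full twist on more than $N$ strands raises $t_N$ by less than it raises $t_\infty$. The same comparison, with $\Upsilon$ in place of $t_N$, underlies \cite{FK17}.

\subsection{The Stable Invariant}

\begin{prop}\label{prop:benn}
If an $n$-strand braid $\beta$ closes to a knot, then $t_\infty(\hat\beta)\ge e(\beta)-n+1$.
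\end{prop}

\begin{proof}
Changing a negative crossing to a positive one raises $e(\beta)$ by $2$. It changes $t_\infty$ by at most $2$, by Theorem \ref{thm:t}. So we may assume that $\beta$ is a positive word with $c$ letters.

Give an element of $X_N(\hat\beta)$ of $q$-degree $j$ and cube degree $h$ the total degree $j+Nh$. Then $d$ is homogeneous, because $\chi_0$ has $q$-degree $1$. Under \eqref{eq:total}, the generator of total homology corresponds to the product of the generators $1\in B$. Its total degree is $-c+Nc$. Hence there is a resolution $\Gamma$ with $h=t_N(\hat\beta)$ wide edges such that $H(X(\Gamma))$ is nonzero in a $q$-degree $j$ with $j+Nh=c(N-1)$.

In the standard basis of $(\C^N)^{\otimes n}$, a wide edge acts by a matrix whose entries have degree at most $1$ in $q$. So the evaluation of $\Gamma$ has degree at most $n(N-1)+h$. By Lemma \ref{lem:parity}, $j\le(n-1)(N-1)+h$. Therefore
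\[
(N+1)\,t_N(\hat\beta)\ge(N-1)(c-n+1).
\]
Now let $N\to\infty$.
\end{proof}

\subsection{The Length of a Full Twist}

The next lemma is a standard consequence of cell theory. For $N=2$ it is due to Sto\v si\'c \cite{Sto09}. The underlying bound on the half twist is part of the work of Elias and Hogancamp \cite{EH17}.

\begin{lemma}\label{lem:length}
The unreduced $\sln$ homology of the closure of the $n$-strand braid $\Delta^{-2}$ vanishes in cube degrees less than $2m(n,N)-n(n-1)$.
\end{lemma}

\begin{proof}
For a Soergel bimodule $M$ on $n$ strands, let $\mathcal H(M)$ be the homology of the tensor product of $M$ with the $n$ closing arcs. This defines an additive functor.

In a resolution of an open braid, the first entries of the Koszul rows form a regular sequence. The quotient is the corresponding Bott--Samelson bimodule, and $\chi_0,\chi_1$ induce the differentials of the Rouquier complex \cite{Ras15}. By Lemma \ref{lem:excl}, the $\sln$ homology of a closed braid is therefore computed by applying $\mathcal H$ to its Rouquier complex. By Theorem \ref{thm:KR}(2) and additivity, the graded dimension of $\mathcal H(M)$ is the quantum trace on $(\C^N)^{\otimes n}$ of the class of $M$ in the Hecke algebra.

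For $x\in S_n$, let $B_x$ be the indecomposable bimodule, whose class is the Kazhdan--Lusztig element $b_x$. Let $\lambda(x)$ be the Robinson--Schensted shape of $x$, with the convention that the identity has one row. The elements $b_x$ for which $\lambda(x)$ has more than $N$ rows span a two-sided ideal. Its irreducible constituents do not occur in $(\C^N)^{\otimes n}$, so it acts as zero. Hence $\mathcal H(B_x\otimes B_y)=0$ if $\lambda(x)$ or $\lambda(y)$ has more than $N$ rows.

Consider the minimal Rouquier complex of $\Delta^{-1}$, which has $B_{w_0}$ in cube degree $-\binom n2$. By \cite[Theorem 6.9 and Remark 6.10]{EW14}, the multiplicity of $B_x$ in cube degree $i-\binom n2$ is, up to sign, the coefficient of $v^i$ in the inverse Kazhdan--Lusztig polynomial of the pair $(x,w_0)$. By the inversion formula \cite[Theorem 3.1]{KL79}, this polynomial is, up to sign, $v^{l(y)}P_{1,y}(v^{-2})$ with $y=w_0x$. Its lowest exponent is at least the value $\mathbf a(y)$ of Lusztig's $\mathbf a$-function, by property P1 of \cite[Chapters 14 and 15]{Lus03}. In type $A$ we have
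\[
\mathbf a(w_0x)=\sum_i\binom{\lambda_i(x)}2 .
\]
So a term $B_x$ whose shape has at most $N$ rows lies in cube degree at least $m(n,N)-\binom n2$. The complex of $\Delta^{-2}$ is homotopy equivalent to the tensor square of this complex, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:twist}
If an $n$-strand braid $\beta$ closes to a knot, then
\[
t_N\big(\widehat{\Delta^2\beta}\big)\le t_N(\hat\beta)+n(n-1)-2m(n,N).
\]
\end{prop}

\begin{proof}
Let $1$ be the identity braid, and put $a=n(n-1)-2m(n,N)$. The braid $\Delta^2$ is pure. So \eqref{eq:virtual} and removal of marks give a homotopy equivalence $\varphi\colon C(\Delta^2)\to C(1)$ over the boundary variables, possibly with a parity shift.

Braid complexes are invertible, so $E^k(\Delta^2,1)\cong E^k(1,\Delta^{-2})$. The dual of an arc is the oppositely oriented arc, up to shifts. The last group is therefore the $\sln$ homology of the closure of $\Delta^{-2}$ in cube degree $k$. It vanishes for $k<-a$ by Lemma \ref{lem:length}.

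By Lemma \ref{lem:lift}, we may take $\varphi$ to have filtration $\ge-a$. Tensor $\varphi$ with the rest of the diagram, which contains the base mark, and set $x_0=0$. The result is a quasi-isomorphism of filtration $\ge-a$, and this gives the inequality.
\end{proof}

\subsection{Distance to Narrow Knots}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:benn},
\[
t_\infty(K)\ge e(\beta)+kn(n-1)-n+1 .
\]
Applying Proposition \ref{prop:twist} $k$ times and then Theorem \ref{thm:t} gives
\[
t_N(K)\le 2g_4(\hat\beta)+kn(n-1)-2k\,m(n,N).
\]
Subtracting, we find
\begin{equation}\label{eq:gap}
t_\infty(K)-t_N(K)\ge2k\,m(n,N)-\operatorname{def}(\beta).
\end{equation}
The difference $t_\infty-t_N$ is a concordance homomorphism bounded in absolute value by $4g_4$. It vanishes on $J$ by Theorem \ref{thm:stab}. Evaluating it on $K\#-J$ proves the theorem.
\end{proof}

If $\beta$ is quasipositive, its standard banded surface gives $2g_4(\hat\beta)\le e(\beta)-n+1$, and Proposition \ref{prop:benn} gives the reverse inequality. So $\operatorname{def}(\beta)=0$, as stated in the introduction. In particular, \eqref{eq:gap} shows that $t_{n-1}<t_\infty$ on $T(n,n+1)$ for $n\ge3$.

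\begin{proof}[Proof of Corollary \ref{cor:conc}]
Take $N=n-1$ in Theorem \ref{thm:main}. By \eqref{eq:m} the right side is positive, so every knot $J$ concordant to $K$ has $\omega(J)\ge n$. Thus $\trunk(J)\ge2n$ and $\cw(J)\ge n$. The bounds on treewidth and distortion follow from $\cw\le4(\tw+1)$ and Proposition \ref{prop:dist}.

In any Morse position of $J$, the intersection counts rise to at least $2n$ and return to zero in steps of two. Their sum is therefore at least $2(2+4+\dots+(2n-2))+2n=2n^2$. A closed $n$-strand braid has a Morse position with $n$ minima followed by $n$ maxima, and this attains both bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
The knot $T(p,q)$ is the closure of $(\sigma_1\cdots\sigma_{p-1})^q=\Delta^{2k}\beta$, where $\beta$ is positive and $k=\lfloor q/p\rfloor\ge q/(2p)$. Since $N\le p/2$, \eqref{eq:m} gives $m(p,N)\ge p^2/(4N)$. Theorem \ref{thm:main} now gives (1).

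For (2), we cut the braid into narrow pieces, in the spirit of Baader \cite{Baa12}. Delete every letter $\sigma_i$ with $i$ divisible by $N$. This uses at most $pq/N$ bands, and it leaves a split union of closed braids on at most $N$ strands each. With at most $p-1$ further bands, we can make each piece a knot by adding crossings and then form the connected sum $J$ of the pieces. The resulting cobordism has genus at most $\frac12(pq/N+p)\le pq/N$.

Stack the summands vertically, and join the highest point of each to the lowest point of the next. This shows that $\trunk(J)\le2N$. Adding the crossings of this diagram one at a time, in order of height, gives a carving of width at most $2N$.
\end{proof}

\appendix

\section{Distortion and Carving Width}\label{app}

That distortion controls sweepouts by spheres is the geometric half of Pardon's argument \cite{Par11}; see also \cite{GG12} and the discussion in \cite{LdM23}. We give the version for diagrams which is used above.

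\begin{prop}\label{prop:dist}
Every knot satisfies $\cw(K)\le63\,\delta(K)$.
\end{prop}

\begin{proof}
Let $\gamma$ be a polygonal representative of $K$ with distortion $\delta$, lying in the interior of a cube. We first cut the cube into boxes.

Suppose a rectangular box has longest side $L$. Any two points of $\gamma$ in the box are at arc distance at most $\sqrt3\,\delta L$, so the part of $\gamma$ in the box has length at most $2\sqrt3\,\delta L$. Consider the cross-sections perpendicular to the longest side and lying in its middle third. By averaging, a set of them of positive measure meet $\gamma$ in at most $6\sqrt3\,\delta$ points. Cut the box along a generic such section, and repeat with both halves.

Each face of each box lies in one cutting rectangle or in the boundary of the original cube. So the boundary of each box meets $\gamma$ in at most $36\sqrt3\,\delta<63\delta$ points. The diameters of the boxes tend to zero. We stop when each box meets at most two consecutive segments of $\gamma$, so that it contains a trivial tangle.

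We now show by induction that the tangle in each box has a diagram in a disk with a carving of width at most $63\delta$. Edges running to the boundary of the disk are included in the count. Moreover, we can prescribe the orientation-preserving identification of the punctured boundary sphere with the standard one.

For the last point, note that two such identifications differ by a product of half twists of adjacent punctures. Each half twist attaches one crossing at the boundary of the disk, and we join this crossing to the root of the carving. The new leaf has at most four boundary edges. The new root has at most as many as the tangle has endpoints.

The smallest boxes have crossingless diagrams, which starts the induction. For a box cut in two, prescribe the identifications so that the two diagrams can be placed side by side along the cutting rectangle. Then join the two carvings at a new root, which again has at most $63\delta$ boundary edges. The original cube gives the required diagram of $K$.
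\end{proof}

\end{document}
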